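\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem*{nnthm}{Theorem}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\wind}{\operatorname{wind}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\xr}[4]{\langle #1,#2\,|\,#3,#4\rangle}

\title{Quantum Traces are a Complete Invariant of Closed Braids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that two braids are conjugate if and only if their $R$-matrix traces agree for all symmetric Kac--Moody algebras, where a trace may be twisted by an automorphism of the Dynkin diagram. There is no hypothesis on the braids, and no ambiguity from reversal of orientation.
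\end{abstract}

\maketitle

\section{Introduction}

In \cite{Rose}, Rose categorified the quantum $\mathfrak{sl}_3$ projectors, and with them the $\mathfrak{sl}_3$ Reshetikhin--Turaev invariant \cite{RT} in every color. One reason for passing to higher rank, to higher colors, and to homology is the hope that quantum invariants will eventually see all of the topology. It is natural to ask whether they are ever \emph{complete}.

For braids that are not closed up the answer is yes, by work of Bar-Natan \cite{BarNatan}. A closed braid in the solid torus is the same thing as a conjugacy class in the braid group, and here there is a well-known obstruction. Quantum invariants do not detect reversal of orientation \cite{Kuperberg,Lin}, while infinitely many $3$-braids are not conjugate to their reverses \cite{BirmanMenasco}. Baldwin and Grigsby \cite{BaldwinGrigsby} showed that annular Khovanov homology has the same defect. Fiedler \cite{Fiedler} constructed invariants of a different kind which distinguish some closed braids from their reverses.

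In this paper we go on from $\mathfrak{sl}_3$ to arbitrary symmetric Cartan matrices. We also allow the holonomy around the solid torus to include an automorphism of the Dynkin diagram. Our main result is the following.

\begin{nnthm}
Two closed braids are isotopic in the solid torus if and only if their quantum traces agree for all symmetric Kac--Moody algebras and all diagram automorphisms.
\end{nnthm}

\noindent Theorem \ref{main} is the precise statement. It uses Kac--Moody algebras of unbounded rank. We do not prove that $\mathfrak{sl}_3$ alone suffices, even up to reversal, and we make no claim about completeness for links in $S^3$.

The idea is that each simple root behaves like a point moving in the disk. An $\mathfrak{sl}_3$ trace counts pairs of fixed points of the braid according to their winding number. A larger Dynkin diagram records how these winding numbers fit together, and a diagram automorphism records how the braid permutes its periodic points. We show that this information can be recovered from the traces, and that it determines the braid.

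Several ingredients come from earlier work. The homological model for $R$-matrices is due to Lawrence \cite{Lawrence} and Schechtman--Varchenko \cite{SV,Varchenko}, and we follow the approach of Martel and Bigelow--Martel \cite{Martel,BigelowMartel}. Jiang and Zheng \cite{JiangZheng} used Lefschetz numbers on configuration spaces to find the periodic orbits forced by a braid, discarding collapsible terms much as we do. Liu \cite{Liu} used twisted Lefschetz numbers to match the periodic orbits of two pseudo-Anosov maps. Recovering a graph from counts of maps into it is an idea of Lov\'asz \cite{Lovasz}, and Section \ref{complete} uses Gallai's modular decomposition \cite{Gallai}.

Section \ref{background} contains the definitions and a summary of results. In Section \ref{trace} we express the traces as sums over periodic points. Section \ref{pA}, the core of the paper, proves that winding numbers determine a pseudo-Anosov map. Section \ref{complete} treats arbitrary braids and ends with an example.

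\section{Background and summary of results}\label{background}

\subsection{Quantum traces}\label{qt}

Fix $n\ge2$. A \emph{datum} consists of
\begin{itemize}
\item a finite set $Y=I\sqcup P$ with $|P|=n$,
\item a permutation $\theta$ of $Y$ preserving $I$, and
\item a symmetric $\theta$-invariant integer matrix $a=(a_{xy})_{x,y\in Y}$ with $a_{xy}<0$ for $x\ne y$, $a_{ii}=2$ for $i\in I$, and $a_{pp}=0$ for $p\in P$.
\end{itemize}
Give $\Z^Y$ the form $(e_x,e_y)=a_{xy}$, and put $\alpha_i=e_i$ and $\lambda_p=-e_p$. Then $(a_{ij})_{i,j\in I}$ is the Cartan matrix of a symmetric Kac--Moody algebra $\mathfrak g$, and each $\lambda_p$ is dominant. Let $U=U_q(\mathfrak g)$ be the quantum group over $\Q(q)$, with
\[
\Delta(E_i)=E_i\otimes K_i^{-1}+1\otimes E_i,\qquad \Delta(F_i)=F_i\otimes1+K_i\otimes F_i .
\]
Let $V_p$ be the integrable module generated by a highest weight vector $v_p$ of weight $\lambda_p$, and let $V=\bigoplus_pV_p$. We grade $V$ by $\Z^Y$, which amounts to enlarging the Cartan subalgebra. Thus $K_i$ acts on vectors of weight $\mu$ by $q^{(\alpha_i,\mu)}$. When $|I|=2$ and $a_{12}=-1$, the $V_p$ are images of $\mathfrak{sl}_3$ projectors.

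We need two standard facts \cite{Lusztig}. First, $V_p$ is the quotient of the free algebra on the $F_i$ by the Serre relations and the left ideal generated by the $F_i^{(\lambda_p,\alpha_i)+1}$. Each of these relations contains some $F_i$ at least twice. So the words in \emph{distinct} letters $F_i$, applied to $v_p$, are bases of the weight spaces in which they lie. Second, the $R$-matrix gives a $U$-linear automorphism $c$ of $V\otimes V$ which satisfies the braid relation and
\begin{equation}\label{R}
c(x\otimes v_p)=q^{(\mu,\lambda_p)}\,v_p\otimes x\qquad\text{for $x$ of weight $\mu$.}
\end{equation}

The braid group $B_n$ therefore acts on $V^{\otimes n}$. So does $\theta$, by permuting the labels of the $F_i$ and the $v_p$, and the two actions commute. Let $\mathcal W\subset V^{\otimes n}$ be the space of weight $-\sum_{y\in Y}e_y$. It has a basis of tensor products of words in which every label of $Y$ occurs exactly once. The \emph{quantum trace} of $\beta\in B_n$ is
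\[
T_{a,\theta}(\beta)=\tr(\theta\beta\,|\,\mathcal W).
\]
This is one coefficient of the Reshetikhin--Turaev invariant of the closure of $\beta$ in the solid torus, with holonomy twisted by $\theta$. We shall see that it is a Laurent polynomial.

\subsection{Winding numbers}

Let $D\subset\C$ be a closed square and $Z$ a set of $n$ interior points with distinct real parts. We view $B_n$ as the mapping class group of $(D,Z)$ relative to $\partial D$, generated by counterclockwise half twists. A representative $f$ is joined to the identity by an isotopy of $D$ relative to $\partial D$, unique up to homotopy.

For distinct fixed points $x,y$ of $f^k$, let $w_k(x,y)\in\Z$ be the number of turns made by $x-y$ when this isotopy is run $k$ times. The function $w_k$ is symmetric, locally constant and $f$-invariant. It vanishes if $x\in\partial D$, and $w_{jk}=jw_k$ where both sides are defined. If $x,b,z$ are distinct fixed points of $f^k$ and $c$ is a path from $b$ to $z$ avoiding $x$, then sweeping $c$ along the isotopy gives
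\begin{equation}\label{wind}
w_k(x,z)-w_k(x,b)=\wind(f^kc-c,\,x).
\end{equation}
Hence we have the following.
\begin{enumerate}
\item[(W)] Suppose $x\notin E$, where $E$ is an $f^k$-invariant open or closed disk, an $f^k$-invariant circle, or a path-connected set fixed pointwise by $f^k$. Then $w_k(x,\cdot)$ is constant on the fixed points of $f^k$ in $E$.
\end{enumerate}

\subsection{Standard representatives}

By Nielsen--Thurston theory \cite{BLM,FM}, each braid has a \emph{standard representative} $f$ of the following form. Remove from $D$ a collar of $\partial D$ and annuli around the canonical reduction curves. What remains is a union of compact \emph{pieces}, permuted by $f$. For a piece $\Sigma$, collapse each boundary circle to a point to get a sphere $S_\Sigma$. We mark these points and the points of $Z\cap\Sigma$, and write $\infty$ for the image of the outer circle. The first return map of $\Sigma$ is either periodic or induces a pseudo-Anosov map of $S_\Sigma$. Finally, by pushing across the collar and the annuli, we arrange that their interiors contain no periodic points.

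Let $k=j!$ with $j$ so large that $f^k$ fixes $Z$ and the periodic pieces pointwise. Let $Y_k(f)$ be the union of $Z$ with the set of fixed points of $f^k$ in the interiors of the pseudo-Anosov pieces. The \emph{winding data of level $k$} is the finite set $Y_k(f)$, together with its subset $Z$, its permutation $f$, and the function $w_k$.

\subsection{Summary of results}

\begin{thm}\label{main}
Let $\beta,\beta'\in B_n$, and let $q_0\in\C^*$ not be a root of unity. The following are equivalent.
\begin{enumerate}
\item $\beta$ and $\beta'$ are conjugate.
\item $T_{a,\theta}(\beta)=T_{a,\theta}(\beta')$ for every datum.
\item These equalities hold at $q=q_0$.
\item Standard representatives of $\beta$ and $\beta'$ have isomorphic winding data of level $j!$ for all large $j$.
\end{enumerate}
\end{thm}

The implications $(1)\Rightarrow(2)\Rightarrow(3)$ are clear. We prove $(3)\Rightarrow(4)\Rightarrow(1)$ in Section \ref{complete}. Since $T_{a,\theta}$ is a linear combination of the characters of the eigenspaces of $\theta$, we obtain a statement in which no twisting appears.

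\begin{cor}
The characters of the absolutely irreducible constituents of the $R$-matrix representations $\mathcal W$ separate the conjugacy classes of $B_n$.
\end{cor}

\section{The trace formula}\label{trace}

Fix a datum and put $m=|I|$. The first subsection is a version of known results \cite{SV,Varchenko,BigelowMartel}. We include the proof in order to keep track of $\theta$.

\subsection{A homological model}

There is a rank one local system $\mathcal L$ over $\Q(q)$ on the space of injective maps $y:Y\to D$, defined as follows. It has a preferred generator wherever the points have distinct real parts. Transport along a generic path multiplies this generator by $q^{\pm a_{xx'}}$ whenever $y(x)$ and $y(x')$ change horizontal order, with the sign $+$ for a counterclockwise exchange.

Let $C$ be the subspace where $y(P)=Z$. Let $C^-\subset C$ be the subspace where some point lies on the bottom side of $D$. A braid acts on $H_*(C,C^-;\mathcal L)$ by transport along its isotopy, and $\theta$ acts by $y\mapsto y\circ\theta^{-1}$.

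\begin{prop}\label{model}
The group $H_j(C,C^-;\mathcal L)$ vanishes for $j\ne m$. There is an isomorphism of $B_n$-modules $H_m(C,C^-;\mathcal L)\cong\mathcal W$, under which $\theta$ acts as $\sgn(\theta|_I)\,\theta$.
\end{prop}

\begin{proof}
Delete the other three sides of $D$. This does not change the homotopy type of the pair, and it makes $C$ a $2m$-manifold with boundary $C^-$. By duality it suffices to compute the Borel--Moore homology of $C$.

Stratify $C$ by the set of $i\in I$ for which $y(i)$ lies vertically above a point of $Z$. Unless this set is all of $I$, the stratum has as a factor a configuration space of a closed half-plane. The height of the lowest point then splits off a factor $[0,\infty)$, so the stratum has no Borel--Moore homology. The remaining stratum is a disjoint union of open $m$-cells, one for each basis element of $\mathcal W$. This proves the vanishing.

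We now describe the dual basis. If the $r$th tensor factor of a basis element is $F_{i_1}\cdots F_{i_s}v_p$, label the $r$th point of $Z$ by $p$. Surround it by a \emph{nest} of disjoint arcs with endpoints on the bottom side, labeled $i_1,\dots,i_s$ from the outside in, and each directed from left to right. The product of the arcs in all the nests is a relative cycle. Orient it by a fixed ordering of $I$, and use the preferred generator at the configuration of left endpoints. This cycle meets the corresponding cell once, transversely, and misses the others. So these cycles identify $H_m$ with $\mathcal W$, and $\theta$ acts as stated.

A half twist affects only two adjacent nests, so it remains to compare it with $c$ on two tensor factors, for any subset of the labels. Add an arc labeled $i$ which surrounds both nests, and push its middle down to the bottom side. It breaks into one arc around each nest. To reach the second arc, the point $i$ passes clockwise over every point $x$ of the first nest, which contributes $\prod_xq^{-a_{ix}}$. Hence adding the arc is the operator $F_i\otimes1+K_i\otimes F_i=\Delta(F_i)$. It evidently commutes with the half twist.

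If the second nest has no arcs, the half twist simply slides the first nest underneath the second puncture. This gives \eqref{R}. By induction on the length of the second word, every basis element is a linear combination of vectors obtained from the $x\otimes v_p$ by applying operators $\Delta(F_i)$. So the half twist equals $c$.
\end{proof}

\subsection{Lefschetz numbers}

Let $f$ represent $\beta$, and suppose $\theta^k=1$. We consider symmetric $\theta$-invariant integer arrays $W=(W_{xx'})_{x\ne x'\in Y}$. A \emph{realization} of $W$ for $f$ is a map $y:Y\to D$, not necessarily injective, such that
\[
y(P)=Z,\qquad f\circ y=y\circ\theta,\qquad w_k(y(x),y(x'))=W_{xx'}\ \text{ whenever }y(x)\ne y(x').
\]

\begin{prop}\label{lefschetz}
There are integers $N_W(\beta)$, almost all zero and independent of $a$, such that
\begin{equation}\label{formula}
T_{a,\theta}(\beta)=(-1)^m\sgn(\theta|_I)\sum_WN_W(\beta)\,q^{\frac2k\sum_{\{x,x'\}}a_{xx'}W_{xx'}}.
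\end{equation}
They are determined by the values of the $T_{a,\theta}(\beta)$ at $q=q_0$, and have the following properties.
\begin{enumerate}
\item If $N_W(\beta)\neq0$, then $W$ has a realization for $f$.
\item Suppose that $W$ has finitely many realizations, that all of them are injective, and that they send $I$ to isolated fixed points of $f^k$ in the interior of $D$. Then
\[
N_W(\beta)=\sum_y\ \prod_O\ind\big(f^{|O|},y(i_O)\big).
\]
Here $y$ runs over the realizations, $O$ runs over the orbits of $\theta$ in $I$, and $i_O\in O$.
\end{enumerate}
\end{prop}

\begin{proof}
The space $C$ is the complement of a subpolyhedron, the collision locus, in a finite union of cubes $D^I$. Remove smaller and smaller regular neighborhoods of this locus, chosen compatibly with $C^-$. We obtain compact polyhedra $C_\epsilon\subset C$ and deformation retractions $r_\epsilon$ onto them, which preserve $C^-$ and move points by at most $\epsilon$.

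Put $\Phi(y)=f\circ y\circ\theta^{-1}$. Let $y$ be a fixed point of $r_\epsilon\Phi:C_\epsilon\to C_\epsilon$. The isotopy followed by the retraction gives a path of injective maps from $y$ to $y\circ\theta$. Concatenating $k$ relabeled copies gives a loop, whose pairwise winding numbers form an array $W$. Transport along the loop is $q^{2\sum a_{xx'}W_{xx'}}$. So transport along the path is the power of $q$ in \eqref{formula}, and in particular that exponent is an integer.

Let $N_W$ be the total index of the fixed points with array $W$, minus the same quantity for the restriction to $C_\epsilon\cap C^-$. The Lefschetz formula with local coefficients \cite{Jiang} and Proposition \ref{model} give \eqref{formula}.

The off-diagonal parts of the matrices $a$ form a semigroup which spans the space of symmetric $\theta$-invariant arrays. At $q=q_0$, distinct $W$ give distinct characters of this semigroup, and distinct characters are linearly independent. So the traces determine the $N_W$, which therefore do not depend on $\epsilon$ or $f$.

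As $\epsilon\to0$, any limit of fixed points with array $W$ is a realization of $W$. This proves (1). Under the hypotheses of (2), it shows that for small $\epsilon$ these fixed points lie near the realizations, where $r_\epsilon\Phi=\Phi$. They are therefore exactly the realizations. Near each of them $\Phi$ is a product of cyclic maps, one for each orbit $O$, and the index of such a map is the index of $f^{|O|}$.
\end{proof}

\section{Pseudo-Anosov pieces}\label{pA}

\subsection{Cross-ratios}

In this section $\varphi:S\to S$ is the pseudo-Anosov return map of a piece of period $\ell$. We write $X_k$ for the fixed set of $\varphi^k$, marked points included. The integer $k$ runs through an infinite sequence that is eventually divisible by every integer.

For a $1$-cycle $\gamma$ in $S\smallsetminus\{x,y\}$, let $\gamma(x,y)$ be its winding number about $x$ minus its winding number about $y$. This is its class in $H_1(S\smallsetminus\{x,y\})$. For distinct $z,b,x,y\in X_k$, and a path $c$ from $b$ to $z$ avoiding $x$ and $y$, put
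\[
\xr zbxy=(\varphi^kc-c)(x,y).
\]
Represent $\infty$ by a point of $\partial D$, and every other collapsed circle by a point of $Z$ inside it. Then \eqref{wind} gives, with $w=w_{k\ell}$,
\begin{equation}\label{cross}
\xr zbxy=w(z,x)-w(b,x)-w(z,y)+w(b,y).
\end{equation}
So this \emph{cross-ratio} is independent of $c$, additive in each pair, and symmetric under exchange of the two pairs.

We fix a nonprincipal ultrafilter on the set of $k$. All limits are taken along it, and statements about sequences are meant for almost all $k$. A \emph{time} is a sequence $t=(t_k)$ with $t_k\in\Z/k$. Two times are \emph{far} if their cyclic distance tends to infinity, and \emph{close} otherwise. For a sequence $x=(x_k)$ with $x_k\in X_k$, put
\[
x[t]=\lim\varphi^{t_k}x_k\in S.
\]
Periodic points are regarded as constant sequences.

We use the following standard facts \cite{FLP}. The sphere has a flat metric in which $\varphi$ is affine, with stretch factor $\lambda>1$. Its cone angles are multiples of $\pi$, and the angle $\pi$ (a \emph{$1$-prong}) occurs only at marked points. Each infinite half-leaf of the two foliations is dense, and each leaf contains at most one periodic point. A Markov partition codes $\varphi$ by a mixing shift of finite type, bijectively on all but finitely many periodic points. This gives:
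\begin{enumerate}
\item[(E)] If $t_1,\dots,t_r$ are pairwise far and $x$ is uniformly distributed on $X_k$, then the law of $(\varphi^{t_1}x,\dots,\varphi^{t_r}x)$ tends to $\mu^r$, where $\mu$ is normalized area.
\end{enumerate}

Call a periodic point \emph{regular} if it is unmarked and has cone angle $2\pi$. All but finitely many are. For regular $b$, let $L(b)$ be the union of the stable and unstable leaves through the orbit of $b$. It is a null set containing no other periodic orbit. A given point of $S$ lies in $L(b)$ for at most two regular orbits.

A point $m\neq b$ on both leaves through $b$ is \emph{homoclinic} to $b$. We write $\gamma_m$ for the loop which runs from $b$ to $m$ along the unstable leaf and returns along the stable leaf.

\begin{lem}\label{polygon}
Let $b$ be regular. Every point of $S$ has arbitrarily small closed disk neighborhoods $R$ such that $\partial R\subset L(b)$ and $\partial R$ is homologous, within finitely many arcs of $L(b)$, to a signed sum of loops $\gamma_m$. In particular, if $x\neq y$ lie outside $L(b)$, then $\gamma_m(x,y)\ne0$ for some $m$.
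\end{lem}

\begin{proof}
By density we may take $R$ to be a polygon whose sides lie alternately in the two leaves through $b$. Subtract from $\partial R$ the alternating sum of the $\gamma_m$ over the corners $m$. What remains is a cycle in one leaf plus a cycle in the other, and each leaf is a line.
\end{proof}

We call such an $R$ a \emph{$b$-polygon}.

\subsection{Probes}

A \emph{hook} from a periodic point $b$ to a periodic point $z$ is a path which leaves $b$ along an unstable leaf and then follows a stable leaf to $z$. It contains no other periodic point.

Suppose $b,z\in X_k$, that $t_1<\dots<t_r<t_1+k$, and that $c_j$ is a hook from $\varphi^{t_j}b$ to $\varphi^{t_j}z$. With indices read cyclically, put $\gamma_j=\varphi^{t_j-t_{j-1}}c_{j-1}-c_j$. Expanding $\varphi^kc_1-c_1$ as a telescoping sum gives
\begin{equation}\label{telescope}
\xr zbxy=\sum_j\gamma_j(\varphi^{t_j}x,\varphi^{t_j}y).
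\end{equation}

The next lemma produces periodic points which test the position of other orbits at chosen times.

\begin{lem}\label{probe}
Let $b$ be regular, let $t_1,\dots,t_r$ be pairwise far, and let $m_j$ be homoclinic to $b[t_j]$. There is a sequence $p$ such that $p[t_j]=m_j$, such that $p[t]=b[t]$ for $t$ far from every $t_j$, and such that
\[
\xr pbxy=\sum_j\gamma_{m_j}(x[t_j],y[t_j])
\]
whenever $x[t_j],y[t_j]\notin\gamma_{m_j}$ for all $j$. If $r=1$, the numbers $\xr{p_k}bxy$ are bounded uniformly in $k$ and in $x,y\in X_k$.
\end{lem}

\begin{proof}
Order the times cyclically, and let $g_j\to\infty$ be the gap from $t_j$ to $t_{j+1}$. Take linear coordinates $(u,s)$ at $b[t_j]$, with $u$ the unstable coordinate. Extend them to a chart $\sigma_j$ on a thin strip along the stable arc to $m_j$, and to a chart $\tau_j$ on a thin strip along the unstable arc. Then $m_j=\sigma_j(0,s_j^0)=\tau_j(u_j^0,0)$, and near $m_j$ we have $\sigma_j(u,s)=\tau_j(u_j^0\pm u,\pm(s-s_j^0))$.

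We look for points $p_j=\sigma_j(u_j,s_j)$ with $\varphi^{g_j}p_j=p_{j+1}$. This amounts to equations of the form
\[
u_j=\pm\lambda^{-g_j}(u_{j+1}^0\pm u_{j+1}),\qquad s_{j+1}=s_{j+1}^0\pm\lambda^{-g_j}s_j .
\]
The right-hand sides define a contraction. So there is a solution, with $u_j=O(\lambda^{-g_j})$ and $s_j\to s_j^0$. Put $p=\varphi^{-t_1}p_1$. It has the stated limits.

Let $c_j$ be the hook through $\sigma_j(0,0)$, $\sigma_j(u_j,0)$ and $p_j$. It converges to the stable arc to $m_j$, and $\varphi^{g_j}c_j$ converges to the unstable arc to $m_{j+1}$. The formula now follows from \eqref{telescope}.

If $r=1$, the loop $\gamma_1$ consists of four leaf arcs of bounded length. Any two points off it can be joined by a path crossing it a bounded number of times, which gives the last statement.
\end{proof}

The following is a converse to Lemma \ref{probe}.

\begin{lem}\label{converse}
Let $b$ be regular, and let $z$ be a sequence with $z_k\ne b$ such that $\xr{z_k}bxy$ is bounded uniformly in $k,x,y$. Then there are pairwise far times $t_1,\dots,t_r$ and loops $\gamma_j\subset L(b)$ such that
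\[
\xr zbxy=\sum_j\gamma_j(x[t_j],y[t_j])
\]
whenever all $x[t_j]$ and $y[t_j]$ lie outside $L(b)$.
\end{lem}

\begin{proof}
Choose $\delta$ so that $\varphi$ is linear on the $\lambda\delta$-balls about the orbit of $b$. Call a time $t$ \emph{bad} if $d(z[t],b[t])\ge\delta$.

Suppose that there are infinitely many pairwise far bad times $t_i$. Pass to a subsequence so that $(z[t_i],b[t_i])$ converges to a pair $(e,e')$, necessarily with $e\neq e'$. Choose a regular $b'$ with $e,e'\notin L(b')$, and pass to a further subsequence on which $b'[t_i]$ is constant. By Lemma \ref{polygon} there is $m$ homoclinic to this point with $\gamma_m(e,e')=u\ne0$. Then $\gamma_m(z[t_i],b[t_i])=u$ for all large $i$. Using $r$ of these times, Lemma \ref{probe} gives $p$ with $\xr p{b'}zb=ru$. By the symmetry of the cross-ratio, this contradicts boundedness when $r$ is large.

So there is a finite maximal family $t_1,\dots,t_r$ of pairwise far bad times. It is nonempty, because an orbit which always stays $\delta$-close to that of $b$ is equal to it. There is a constant $T$ such that, for almost all $k$, the orbit of $z_k$ is $\delta$-close to that of $b$ on each interval $[t_j+T,\,t_{j+1}-T]$. Otherwise, by choosing for each $k$ the violation farthest from the $t_j$, we would obtain a new bad time.

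On each such interval the linear charts provide hooks from the orbit of $b$ to that of $z_k$, and $\varphi$ carries each of these hooks to the next. Since the lengths of the intervals tend to infinity, the first hook converges to an arc of a stable leaf in $L(b)$, and the last hook converges to an arc of an unstable leaf in $L(b)$. Let $c_j$ be the image of the first hook under $\varphi^{-T}$. The loops in \eqref{telescope} then converge uniformly to loops in $L(b)$, and the result follows.
\end{proof}

\subsection{Indecomposability}

\begin{prop}\label{nosplit}
For all large $k$, there is no partition $X_k=J\sqcup J'$ with $|J|,|J'|\geq2$ such that $\xr zbxy=0$ for all distinct $z,b\in J$ and all distinct $x,y\in J'$.
\end{prop}

\begin{proof}
Suppose not, and restrict to those $k$ for which such a partition exists. Each periodic point lies in $J$ for almost all $k$, or in $J'$ for almost all $k$. We may assume that infinitely many lie in $J$.

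\smallskip\noindent\textbf{Step 1.} \emph{There are sequences $x,y$ in $J'$ and a time $t_0$ with $x[t_0]\ne y[t_0]$.}

Take any $x_k\neq y_k$ in $J'$. We may suppose that the largest distance between $\varphi^tx_k$ and $\varphi^ty_k$ tends to $0$. This is possible only because of the $1$-prongs. Near each $1$-prong use linear coordinates $(u,s)\sim(-u,-s)$. Fix a small $\delta$, and call a maximal time interval which $x_k$ spends within $\delta$ of the $1$-prongs a \emph{visit}. Not every time belongs to a visit, since otherwise $x_k$ and $y_k$ would be the same $1$-prong.

Outside the visits the two orbits are joined by unique short geodesics. The map $\varphi$ sends geodesics to geodesics, and no nonconstant geodesic is periodic. So there is a visit for which the short geodesic just before it is not carried to the short geodesic just after it.

Lift the first geodesic to a segment in the plane, and follow it through the visit. At the end its endpoints must be nearly opposite. Hence the length of the visit tends to infinity. It follows that the $s$-coordinates of the two endpoints start at size comparable to $\delta$, have the same sign, and end near $0$. Therefore, at the exit time $t_0$, the points $x[t_0]=y[t_0]=e$ lie on the unstable separatrix of a $1$-prong $A$, at distance at least $\delta$ from $A$. Moreover, $\varphi^{t_0}x_k$ and $\varphi^{t_0}y_k$ lie on \emph{opposite sides} of this separatrix.

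Choose $m$ on both separatrices of $A$ so that the stable arc from $A$ to $m$ is shorter than $\delta/2$. The unstable arc from $A$ to $m$ then contains $e$ in its interior. The construction in Lemma \ref{probe} with $r=1$ applies in the coordinates at $A$. It gives $p$ with $p[t_0]=m$, whose loop coincides near $e$ with the unstable separatrix. With $A'=\varphi^{-t_0}A$ we get $\xr p{A'}xy=\pm1$. So $p$ or $A'$ lies in $J'$. As $m\ne e$ and $A\neq e$, we may use it in place of $y$.

\smallskip\noindent\textbf{Step 2.} Choose distinct periodic points $b_1,b_2\in J$, and times $t_1,t_2$ so that $t_0,t_1,t_2$ are pairwise far. Choose a regular $b\in J$ so that $L(b)$ avoids $b_1$, $b_2$ and all the $x[t_j]$ and $y[t_j]$. For $m_j$ homoclinic to $b[t_j]$, put
\[
u_j=\gamma_{m_j}(x[t_j],y[t_j]),\qquad v_j=\gamma_{m_j}(b_1[t_j],b_2[t_j]).
\]
By Lemma \ref{polygon} we can arrange that $u_0$, $v_1$ and $v_2$ are nonzero.

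For nonempty $E\subset\{0,1,2\}$, let $p_E$ be given by Lemma \ref{probe} for the times indexed by $E$. These sequences are distinct. If $\sum_Eu_j\ne0$, then $\xr{p_E}bxy\ne0$, so $p_E\in J'$. If $E$ and $E'$ are two such sets, then $\xr{p_E}{p_{E'}}{b_1}{b_2}=0$, that is, $\sum_Ev_j=\sum_{E'}v_j$.

Comparing $\{0\}$ with $\{0,1\}$ and with $\{0,2\}$ forces $u_1=u_2=-u_0$. Comparing $\{1\}$ with $\{1,2\}$ then gives $v_2=0$, a contradiction.
\end{proof}

\subsection{Rigidity}

Let $\psi:S'\to S'$ be a second such pseudo-Anosov map. Suppose that we are given bijections $h_k:X_k(\varphi)\to X_k(\psi)$ which intertwine $\varphi$ and $\psi$ and preserve cross-ratios. For a periodic point $b$, the point $h_k(b)$ has the same period as $b$, so it is constant for almost all $k$. Call it $h(b)$.

\begin{prop}\label{rigid}
For every $k_0$ there is an orientation-preserving homeomorphism $H:S\to S'$ with $H\varphi=\psi H$ which agrees with $h$ on $X_{k_0}(\varphi)$.
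\end{prop}

\begin{proof}
For a sequence $x$, write $x'=(h_kx_k)$. Call $b$ \emph{good} if $b$ and $h(b)$ are both regular. All but finitely many periodic points are good.

\smallskip\noindent\textbf{Step 1.} \emph{Pulling back a polygon.} Let $b$ be good, and let $R\subset S'$ be a small $h(b)$-polygon. Write $\partial R$ as a signed sum of loops $\gamma_m$. For each $m$ apply Lemma \ref{probe} to $\psi$, with the single time $0$. The resulting sequences have bounded cross-ratios with $h(b)$, so Lemma \ref{converse} applies to their preimages under $h_k$. Add the resulting formulas, merging close times by applying powers of $\varphi$ to the loops. We obtain pairwise far times $t_1,\dots,t_r$ and integer-valued functions $G_j$ such that
\begin{equation}\label{pullback}
1_R(x'[0])=\sum_jG_j(x[t_j])
\end{equation}
whenever $x'[0]\notin L(h(b))$ and every $x[t_j]\notin L(b)$. Each $G_j$ is locally constant off a compact subset of $L(b)$. The additive constant has been absorbed into $G_1$.

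Consider the limit law of $(\varphi^{t_1}x,\dots,\varphi^{t_r}x,h_kx)$ for uniform $x\in X_k$. Every point in its support has the form $(x[t_1],\dots,x[t_r],x'[0])$ for some sequence $x$. Its marginals are area measures, so \eqref{pullback} holds almost surely. By (E) the summands on the right are independent, while their sum takes exactly two values. So exactly one $G_j$ is nonconstant. We call it $G_R$, absorb the other summands into it, and call the corresponding time $t_R$.

\smallskip\noindent\textbf{Step 2.} \emph{Constructing $H$.} If $R_1$ and $R_2$ are disjoint polygons, possibly for different good points, then $t_{R_1}$ and $t_{R_2}$ are close. Otherwise the disjoint events $h_kx\in R_1$ and $h_kx\in R_2$ would be independent in the limit. Any two small polygons are disjoint from a third. So, after composing the $G_R$ with powers of $\varphi$, we may assume that all the $t_R$ equal one time $t$.

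Let $\Gamma\subset S\times S'$ be the support of the limit law of $(\varphi^tx,h_kx)$. It is closed and invariant under $\varphi\times\psi$, and it projects onto both factors. By local constancy,
\begin{equation}\label{support}
1_R(y')=G_R(y)\qquad\text{for }(y,y')\in\Gamma\text{ with }y\notin L(b)\text{ and }y'\notin\partial R.
\end{equation}
Suppose that $(y,y_1')$ and $(y,y_2')$ lie in $\Gamma$ and that $y'_1\ne y_2'$. Choose a good $b$ with $y\notin L(b)$, and an $h(b)$-polygon which contains $y_1'$ in its interior and misses $y_2'$. This contradicts \eqref{support}. So $\Gamma$ is the graph of a continuous surjection $H$, and $H\varphi=\psi H$.

Now apply the same argument to the maps $h_k^{-1}$, and shift time by $t$. We get a time $s$ and a continuous map $H'$ such that the limit law of $(\psi^sh_kx,\varphi^tx)$ is carried by the graph of $H'$. In the limit, $h_kx$ is then a function of $\psi^sh_kx$. By (E), $s$ is close to $0$, so we may regard it as an integer. Then $H'\psi^sH$ is the identity, and $H$ is a homeomorphism.

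\smallskip\noindent\textbf{Step 3.} \emph{Periodic points and orientation.} Let $z$ be periodic, and choose a good $b$ outside its orbit. Then \eqref{pullback} applies to $z$ and gives $1_R(h(z))=G_R(z[t])$. By \eqref{support}, this equals $1_R(H(z[t]))$ whenever $H(z[t])\notin\partial R$. Taking $R$ to be small neighborhoods of $h(z)$ shows that $H(z[t])=h(z)$.

By Lemmata \ref{polygon} and \ref{probe}, some four periodic points have a nonzero cross-ratio. It stays nonzero when the period is replaced by a multiple. Replace $k_0$ by a multiple so that these points lie in $X_{k_0}$, and replace $H$ by $H\varphi^{i}$, where $i\equiv t \pmod{k_0}$. Now $H$ agrees with $h$ on $X_{k_0}$. An orientation-reversing conjugacy changes the signs of all cross-ratios, whereas $h$ preserves them. So $H$ preserves orientation.
\end{proof}

\section{Completeness}\label{complete}

\subsection{Modules}

Let $f$ be a standard representative. Take $k=j!$ so large that Proposition \ref{nosplit} applies to all the pseudo-Anosov pieces, and write $Y=Y_k(f)$ and $w=w_k$. A nonempty subset $J\subset Y$ is a \emph{module} if $w(y,\cdot)$ is constant on $J$ for each $y\notin J$. A nonempty intersection of modules is a module.

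For a piece $\Sigma$, let $Y(\Sigma)$ be the set of points of $Y$ inside its outer boundary. This is a module by (W). It is partitioned into the \emph{children} of $\Sigma$: the single points of $Y\cap\Sigma$, and the sets $Y(\Sigma')$ for the pieces $\Sigma'$ immediately inside $\Sigma$. The function $w$ descends to pairs of distinct children. There are two cases.

If $\Sigma$ is pseudo-Anosov of period $\ell$, its children correspond to the points of $X_{k/\ell}\smallsetminus\{\infty\}$, and there are at least three of them. They are \emph{prime}, in the sense that no proper set of two or more children is a module. Indeed, by \eqref{cross}, such a set and its complement in $X_{k/\ell}$ would contradict Proposition \ref{nosplit}.

If $\Sigma$ is periodic, then $w$ takes a single value $c(\Sigma)$ on pairs of children, because the space of pairs of distinct points in $\Sigma$ is connected. For adjacent periodic pieces these values differ. Their difference is the twist of $f^k$ about the curve between the pieces, and this is nonzero since the canonical reduction system is unchanged by taking powers \cite{BLM}.

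\begin{lem}\label{modules}
The modules with at least two elements are the sets $Y(\Sigma)$ and the unions of two or more children of a periodic piece. Consequently:
\begin{enumerate}
\item every module with at least two elements contains at least two points of $Z$;
\item if $x\in Y\smallsetminus Z$ and $J$ is a module not containing $x$, then $J\cup\{x\}$ is not a module.
\end{enumerate}
\end{lem}

\begin{proof}
The sets listed are modules. Conversely, let $J$ be a module with $|J|\geq2$, and let $\Sigma$ be the innermost piece with $J\subset Y(\Sigma)$. The children meeting $J$ form a module of at least two children. So all the children meet $J$ if $\Sigma$ is pseudo-Anosov. It remains to show that $J$ contains each child that it meets.

Suppose that a child $Q=Y(\Sigma')$ meets both $J$ and its complement. For $z\in Q\smallsetminus J$, $z'\in Q\cap J$ and $y\in J\smallsetminus Q$, we have $w(z,z')=w(z,y)$. It follows that $w$ takes one value $c$ between $Q$ and all the other children meeting $J$, and the same value between $Q\cap J$ and $Q\smallsetminus J$.

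The first statement rules out primeness, so $\Sigma$ is periodic and $c=c(\Sigma)$. The second statement divides the children of $\Sigma'$ into two nonempty classes with all values between them equal to $c$. (If $J$ cuts one of these children, take that child as one class.) So $\Sigma'$ is also periodic and $c(\Sigma')=c$, a contradiction.

Statement (1) is now clear. For (2), let $\Sigma$ be the pseudo-Anosov piece containing $x$. If $J\cup\{x\}$ is a module, then it contains $Y(\Sigma)$. Hence $J\cap Y(\Sigma)=Y(\Sigma)\smallsetminus\{x\}$ is a module, which contradicts primeness.
\end{proof}

\subsection{From traces to winding data}

Use the winding data of $f$ as part of a datum: take $P=Z$, $I=Y\smallsetminus Z$ and $\theta=f|_Y$, and let $W=w$.

\begin{lem}\label{realize}
Let $g$ be a standard representative of any $n$-braid, such that $g^k$ fixes $Z$ and the periodic pieces pointwise. Then every realization $y$ of $W$ for $g$ is injective and has image in $Y_k(g)$.
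\end{lem}

\begin{proof}
A fiber of $y$ is a module of $W$ containing at most one element of $P$. By Lemma \ref{modules}(1), $y$ is injective. Suppose $y(i)\notin Y_k(g)$ for some $i\in I$. Since $y(i)$ is periodic, it lies in a periodic piece, on the boundary of a pseudo-Anosov piece, or on $\partial D$.

Suppose that $y(i)$ lies in a periodic piece $\Sigma$. If another $y(x)$ lies in $\Sigma$, then $\{i,x\}$ is a module by (W), contrary to Lemma \ref{modules}(1). Otherwise $\Sigma$ contains no point of $Z$, so it has an inner boundary circle. Let $J$ be the set of elements mapped inside this circle. We can move $y(i)$ to the circle within $\Sigma$ without changing its winding numbers with the other points. So (W) shows that $J$ and $J\cup\{i\}$ are both modules, contrary to Lemma \ref{modules}(2).

In the remaining cases $y(i)$ lies on a $g^k$-invariant circle which avoids $Z$ and encloses some of its points. By (W), the elements mapped to this circle form a module, so $i$ is the only one. Let $J$ be the set of elements mapped strictly inside the circle. Applying (W) to the open and the closed disk shows that $J$ and $J\cup\{i\}$ are modules. This is again a contradiction.
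\end{proof}

\begin{proof}[Proof of $(3)\Rightarrow(4)$ in Theorem \ref{main}]
Let $f$ and $f'$ be standard representatives of $\beta$ and $\beta'$, and take $k=j!$ large enough for both. By Lemma \ref{realize}, the realizations of $W$ for $f$ are the automorphisms of its winding data. These permute the orbits of $f$ and preserve their lengths. So all of them contribute the same product of indices in Proposition \ref{lefschetz}(2).

An unmarked fixed point of a pseudo-Anosov map has $p\ge2$ prongs, and its index is $1$ or $1-p$. Thus the product is nonzero, and $N_W(\beta)\ne0$.

By (3) and Proposition \ref{lefschetz}, $N_W(\beta')\neq0$, so $W$ has a realization for $f'$. By Lemma \ref{realize}, this is an injection $Y_k(f)\to Y_k(f')$ which preserves $Z$ and $w_k$ and intertwines $f$ with $f'$. There is likewise an injection in the other direction. The sets are finite, so both are bijections.
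\end{proof}

\subsection{From winding data to braids}

\begin{proof}[Proof of $(4)\Rightarrow(1)$ in Theorem \ref{main}]
Let $h_k$ be isomorphisms of winding data. After passing to a subsequence, they all restrict to the same permutation $h$ of $Z$.

By Lemma \ref{modules}, the sets $Y(\Sigma)$ are exactly the modules with at least two elements which are nested with, or disjoint from, every other module. So $h_k$ induces a bijection $\Sigma\mapsto\Sigma'$ from the pieces of $f$ to those of $f'$. It is determined by $h$, since a piece is determined by the points of $Z$ inside it. It is equivariant and respects children. It also respects type, since $\Sigma$ is periodic exactly when $w$ is constant on pairs of its children. In particular, $h$ matches the marked points of $S_\Sigma$ with those of $S_{\Sigma'}$, where $\infty\mapsto\infty$.

Choose one piece $\Sigma$ in each orbit, of period $\ell$ say. We claim that some orientation-preserving homeomorphism $S_\Sigma\to S_{\Sigma'}$ conjugates the return maps and induces this matching.

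If $\Sigma$ is pseudo-Anosov, then $h_k$ gives equivariant bijections between the sets $X_{k/\ell}$. These preserve cross-ratios by \eqref{cross}, so Proposition \ref{rigid} applies.

If $\Sigma$ is periodic, its return map is conjugate to a rotation of the plane $S_\Sigma\smallsetminus\{\infty\}$. Following two points on the outer boundary shows that the angle is $2\pi\ell\,c(\Sigma)/k$ modulo $2\pi$. The same angle occurs for $\Sigma'$. Any equivariant bijection between finite invariant sets of a rotation extends to an orientation-preserving equivariant homeomorphism. To see this, match the sets in the quotient plane, and then push points around the center to correct the lift. This proves the claim.

Extend these homeomorphisms equivariantly to all the pieces. They respect the nesting of the pieces, so their isotopy classes are induced by a braid $\gamma$ which acts on $Z$ by $h$. The braids $\beta_1=\gamma\beta\gamma^{-1}$ and $\beta'$ preserve the same curves and induce the same mapping classes of the marked spheres. Hence $\beta'=\beta_1\tau$, where $\tau$ is a product of Dehn twists about these curves and $\partial D$ \cite[Section 3.6]{FM}.

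Conjugating $\beta'$ by such twists, we may assume that $\tau$ involves at most one curve from each orbit of curves. Then $\beta'^k=\beta_1^k\tau'$. Here $\tau'$ twists about each curve by a positive multiple of the exponent that $\tau$ has on the orbit of that curve.

The pure braids $\beta'^k$ and $\beta_1^k$ have the same winding numbers on $Z$, so those of $\tau'$ vanish. The winding number of $\tau'$ for two points of $Z$ in different children of a piece is, up to sign, the sum of its exponents on the curves enclosing that piece. Working from $\partial D$ inward, we find that all the exponents vanish. So $\tau=1$.
\end{proof}

We finish by illustrating the role of $\theta$.

\begin{ex}
Let $\beta^{\mathrm{rev}}$ be the braid obtained by reading a word for $\beta$ backwards. The contravariant form makes $c$ self-adjoint and $\theta$ orthogonal, so
\[
T_{a,\theta}(\beta^{\mathrm{rev}})=T_{a,\theta^{-1}}(\beta).
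\]
This is why untwisted traces cannot detect reversal. By Theorem \ref{main}, $\beta$ is conjugate to $\beta^{\mathrm{rev}}$ exactly when $T_{a,\theta}(\beta)=T_{a,\theta^{-1}}(\beta)$ for all data. In particular, quantum traces distinguish every pair of non-conjugate $3$-braids related by a flype.

The mechanism is already visible when $I=\emptyset$. Let $\beta\in B_6$ be the product of $\sigma_1\sigma_2(\sigma_4\sigma_5)^4$ with a pure braid. Choose the pure braid so that the two $3$-cycles $(x_i)$ and $(y_j)$ of $\beta$, indexed by $\Z/3$, satisfy
\[
w_3(x_i,x_j)=1,\qquad w_3(y_i,y_j)=4,\qquad w_3(x_i,y_j)=c_{j-i},
\]
with $c_0,c_1,c_2$ distinct. Let $\theta$ be the permutation of $\beta$, and let $W$ be this array. Then $N_W(\beta)>0$. Reversal replaces $(c_0,c_1,c_2)$ by $(c_0,c_2,c_1)$, which is not a cyclic shift of it. So $N_W(\beta^{\mathrm{rev}})=0$, and some trace $T_{a,\theta}$ distinguishes the two braids.
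\end{ex}

\begin{thebibliography}{99}

\bibitem{BaldwinGrigsby} J. A. Baldwin and J. E. Grigsby, Categorified invariants and the braid group, arXiv:1212.2222.

\bibitem{BarNatan} D. Bar-Natan, Vassiliev and quantum invariants of braids, arXiv:q-alg/9607001.

\bibitem{BigelowMartel} S. Bigelow and J. Martel, Quantum groups from homologies of configuration spaces, arXiv:2405.06982.

\bibitem{BLM} J. S. Birman, A. Lubotzky and J. McCarthy, Abelian and solvable subgroups of the mapping class group, \emph{Duke Math. J.} 50 (1983).

\bibitem{BirmanMenasco} J. S. Birman and W. W. Menasco, A note on closed 3-braids, arXiv:0802.1072.

\bibitem{FM} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton Univ. Press, 2012.

\bibitem{FLP} A. Fathi, F. Laudenbach and V. Po\'enaru, \emph{Travaux de Thurston sur les surfaces}, Ast\'erisque 66--67 (1979).

\bibitem{Fiedler} T. Fiedler, Isotopy invariants for closed braids and almost closed braids via loops in stratified spaces, arXiv:math/0606443.

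\bibitem{Gallai} T. Gallai, Transitiv orientierbare Graphen, \emph{Acta Math. Acad. Sci. Hungar.} 18 (1967).

\bibitem{Jiang} B. Jiang, Estimation of the number of periodic orbits, \emph{Pacific J. Math.} 172 (1996).

\bibitem{JiangZheng} B. Jiang and H. Zheng, A trace formula for the forcing relation of braids, \emph{Topology} 47 (2008).

\bibitem{Kuperberg} G. Kuperberg, Detecting knot invertibility, arXiv:q-alg/9712048.

\bibitem{Lawrence} R. J. Lawrence, Homological representations of the Hecke algebra, \emph{Comm. Math. Phys.} 135 (1990).

\bibitem{Lin} X.-S. Lin, Finite type link invariants and the non-invertibility of links, arXiv:q-alg/9601019.

\bibitem{Liu} Y. Liu, Finite-volume hyperbolic 3-manifolds are almost determined by finite quotient groups, \emph{Invent. Math.} 231 (2023).

\bibitem{Lovasz} L. Lov\'asz, Operations with structures, \emph{Acta Math. Acad. Sci. Hungar.} 18 (1967).

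\bibitem{Lusztig} G. Lusztig, \emph{Introduction to quantum groups}, Birkh\"auser, 1993.

\bibitem{Martel} J. Martel, A homological model for $U_q\mathfrak{sl}(2)$ Verma modules and their braid representations, arXiv:2002.08785.

\bibitem{RT} N. Yu. Reshetikhin and V. G. Turaev, Ribbon graphs and their invariants derived from quantum groups, \emph{Comm. Math. Phys.} 127 (1990).

\bibitem{Rose} D. E. V. Rose, A categorification of quantum $\mathfrak{sl}_3$ projectors and the $\mathfrak{sl}_3$ Reshetikhin--Turaev invariant of tangles, \emph{Quantum Topol.} 5 (2014).

\bibitem{SV} V. Schechtman and A. Varchenko, Quantum groups and homology of local systems, in \emph{Algebraic geometry and analytic geometry (Tokyo, 1990)}, Springer, 1991.

\bibitem{Varchenko} A. Varchenko, \emph{Multidimensional hypergeometric functions and representation theory of Lie algebras and quantum groups}, World Scientific, 1995.

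\end{thebibliography}

\end{document}
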